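\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\newcommand{\GC}{G_{\mathbb C}}
\newcommand{\DC}{\Delta_{\mathbb C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Stable harmonic maps and Hermitian symmetric spaces.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Stable harmonic maps from a simply connected compact symmetric space of non--zero
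Euler characteristic to a Hermitian symmetric space of compact type are classified.
In particular, every stable harmonic map between irreducible Hermitian symmetric
spaces of compact type is shown to be holomorphic or antiholomorphic. The proof rests
on an algebraicity theorem for functions on a compact Lie group whose logarithm has
constant Laplacian.
\end{abstract}

\section{Introduction.}

A holomorphic map between compact K\"ahler manifolds minimizes energy in its homotopy
class~\cite{Lich}, so it is a stable harmonic map. The converse has been studied since
the work of Siu and Yau~\cite{SY} on the Frankel conjecture. For maps into an
irreducible Hermitian symmetric space of compact type it holds, up to complex
conjugation, if the source is a closed Riemann surface~\cite{BBBR} or a complex
projective space~\cite{Oh,BBBR,OU}.

These results leave the question whether every stable harmonic map between
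irreducible Hermitian symmetric spaces of compact type is holomorphic or
antiholomorphic. To the best of my knowledge it has remained open for sources of rank
at least two, such as Grassmannians and quadrics. The purpose of this paper is to give
an affirmative answer, with no condition on the rank or the homotopy class of the map.
More generally, we find all stable harmonic maps to such targets from simply connected
compact symmetric spaces of non--zero Euler characteristic (Theorem~\ref{Thm_Main}).

In Section~\ref{S_PHM} we recall how the symmetries of the target force a stable map
to pull holomorphic functions back to harmonic ones. The homogeneous coordinates of
such a map can be normalized to satisfy
\begin{equation}\label{Eq_Main}
P\,\Delta P-\la\nabla P,\nabla P\ra=\lambda P^2,\qquad \lambda\in\C,
\end{equation}
on a compact Lie group. In Section~\ref{S_Alg} we prove that every real analytic
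solution of~(\ref{Eq_Main}) is a matrix coefficient of a finite dimensional
representation. This makes the problem algebraic, and Section~\ref{S_Stable} solves it
with the help of highest weights and the Poincar\'e--Hopf theorem.

\section{Pseudo harmonic morphisms.}\label{S_PHM}

\textbf{The second variation.} Manifolds are connected and maps are smooth. Riemannian
metrics are extended complex \emph{bilinearly}, and
$\Delta=\operatorname{div}\nabla$. If $M$ is compact and $u:M\to Y$ is harmonic, the
Hessian of the energy at $u$ is
\[
I(V,V)=\int_M |\nabla V|^2-\la\mathcal RV,V\ra,\qquad
\mathcal RV=\sum_i R^Y(V,u_*e_i)u_*e_i,
\]
where $V\in\Gamma(u^*TY)$ and $(e_i)$ is an orthonormal frame. We call $u$
\textit{stable} if $I\ge0$. The term weakly stable is also in use.

\begin{definition}[\cite{Lou}]
A map $u$ from a Riemannian manifold to a complex manifold is a \textit{pseudo
harmonic morphism} if $f\circ u$ is harmonic for every local holomorphic function $f$.
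\end{definition}

Applying the definition to products we obtain
\begin{equation}\label{Eq_Null}
\la\nabla (f\circ u),\nabla (f'\circ u)\ra=0
\end{equation}
for all local holomorphic functions $f,f'$. The composition of $u$ with a holomorphic
map is again a pseudo harmonic morphism.

\begin{proposition}\label{Prop_Stable}
A stable harmonic map $u$ from a compact manifold to an irreducible Hermitian
symmetric space $(Y,J)$ of compact type is a pseudo harmonic morphism.
\end{proposition}

\begin{proof}
Let $(W_\alpha)$ be a basis of Killing fields on $Y$, orthonormal for an invariant
scalar product. Each $W_\alpha\circ u$ lies in the kernel of $I$. By irreducibility,
$\sum W_\alpha\otimes W_\alpha$ is a multiple of the inverse metric, so it is
$J$--invariant. Since $J$ is parallel,
\[
\sum_\alpha I(JW_\alpha\circ u,JW_\alpha\circ u)=
\sum_\alpha I(W_\alpha\circ u,W_\alpha\circ u)=0 .
\]
By stability each $JW_\alpha\circ u$ also lies in the kernel of $I$, that is, in the
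kernel of $\nabla^*\nabla-\mathcal R$. As $\nabla^*\nabla$ commutes with $J$ and the
$W_\alpha$ span $TY$, the endomorphism $\mathcal R$ commutes with $J$.

Put $v_i=(u_*e_i)^{1,0}$. For $\bar V\in T^{0,1}Y$ the $(1,0)$--part of
$\mathcal R\bar V$ is $\sum R^Y(\bar V,v_i)v_i$, and this must vanish. Thus the
curvature operator of $Y$ on $S^2T^{1,0}Y$ annihilates $\sum v_i\otimes v_i$. For
irreducible $Y$ this operator is invertible~\cite{CV,Bor}. Hence
\begin{equation}\label{Eq_PHWC}
\sum_i v_i\otimes v_i=0 .
\end{equation}
The Hessian of a holomorphic function $f$ on a K\"ahler manifold has type $(2,0)$.
Since $u$ is harmonic, $\Delta(f\circ u)=\sum\nabla df(v_i,v_i)=0$.
\end{proof}

This proposition is not new. Relation~(\ref{Eq_PHWC}) is due to Burns, Burstall, de
Bartolomeis and Rawnsley~\cite{BBBR}, see also Chen~\cite{Chen}, and the averaging
method goes back to Lawson and Simons~\cite{LS}. The same relation appears in recent
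work on maps of low index from spheres~\cite{CWZ} and on tangent maps~\cite{GGZ}. On a
Riemann surface it implies at once that $u$ is holomorphic or antiholomorphic. In
higher dimensions there are many other local solutions~\cite{BW}, and our argument for
excluding them is global.

\medskip

\textbf{Normalized lifts.} From now on $G$ is a compact simply connected Lie group of
dimension $n\ge3$ with a bi--invariant metric. In particular $G$ is semisimple and
$H^2(G;\mathbb Z)=0$. Therefore every map $u:G\to\PP^N$ has a \textit{lift}
$F:G\to\C^{N+1}\setminus\{0\}$ with $[F]=u$. A \textit{component} of $F$ is a function
$\ell\circ F\not\equiv0$, where $\ell$ is a linear form. We call $F$
\textit{normalized} if there is a constant $\lambda$ such that $\Delta\log P=\lambda$
on $\{P\ne0\}$ for all components $P$.

\begin{lemma}\label{Lem_Lift}
A pseudo harmonic morphism $u:G\to\PP^N$ has a normalized lift, unique up to a
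constant factor. Its components are real analytic and satisfy~(\ref{Eq_Main}).
\end{lemma}

\begin{proof}
Take any lift $F$. If $P,Q$ are components, then $P/Q$ is harmonic where $Q\neq0$, and
$\log(P/Q)$ is harmonic where $PQ\ne0$. So the functions $\Delta\log P$ patch together
to a smooth function $b$ on $G$. Let $\lambda$ be its mean value and solve
$\Delta\psi=\lambda-b$. Then $e^\psi F$ is normalized. Two normalized lifts differ by
a factor $e^\psi$ with $\Delta\psi$ constant, so $\psi$ is constant.

Near any point some component $Q$ of the normalized lift is non--zero. The functions
$\log Q$ and $P/Q$ have constant Laplacian there, so they are real analytic. Finally,
(\ref{Eq_Main}) is the equation $\Delta\log P=\lambda$ multiplied by $P^2$.
\end{proof}

\section{An algebraicity theorem.}\label{S_Alg}

\textbf{Analytic preliminaries.} Let $\GC$ be the complexification of $G$. We regard
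an orthonormal basis $(X_a)$ of $\g$ as left invariant vector fields on $\GC$ and write
$X_a=Z_a+\bar Z_a$ with $Z_a$ holomorphic. Then $[Z_a,\bar Z_b]=0$ and
$[Z_a,Z_b]=\sum c_{abc}Z_c$, where $c_{abc}$ is real and totally skew. Put
\[
\DC=\sum Z_a^2,\qquad \la\nabla S,\nabla S'\ra=\sum Z_aS\cdot Z_aS' .
\]
On holomorphic functions these extend the corresponding operations on $G$.

A \textit{slice} is a coset $gG\subset\GC$. We identify it with $G$ by $x\mapsto gx$,
so that $\Delta=\sum X_a^2$ on every slice. Geodesic balls in a slice are denoted by
$B_r$, and their radii are always less than a small constant $r_0=r_0(G)$.

The quotient $\GC/G$ is a symmetric space of non--compact type, with unit speed
geodesics $t\mapsto z\exp(it\xi)G$, where $\xi\in\g$, $|\xi|=1$. Let $\sigma(z)$ be the
distance from $zG$ to the base point, and put $\Omega_\tau=\{\sigma<\tau\}$. This is a
relatively compact domain with smooth boundary, and it is a union of slices. For a unit
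vector $\eta\in\g$ and $t\in\C$ we have
\begin{equation}\label{Eq_Lip}
\sigma(z\exp t\eta)\le\sigma(z)+|\im t| .
\end{equation}
If $\sigma(z)>0$, let $\xi_z\in\g$ be the unit vector such that
$\sigma(z\exp it\xi_z)=\sigma(z)+t$ for $t\ge-\sigma(z)$. By Taylor's formula, for
small $\zeta\in\g_{\C}$,
\begin{equation}\label{Eq_Taylor}
\sigma(z\exp\zeta)\le\sigma(z)+\la\xi_z,\im\zeta\ra+C_0|\zeta|^2,
\end{equation}
where $C_0$ is uniform on compact subsets of $\{\sigma>0\}$.

Throughout this section $P\not\equiv0$ is a real analytic solution of~(\ref{Eq_Main})
on $G$. Let $\tau\in(0,\infty]$ be the largest number such that $P$ extends
holomorphically to $\Omega=\Omega_\tau$. Equation~(\ref{Eq_Main}) holds on $\Omega$
with $\DC$ in place of $\Delta$. For every slice $gG\subset\Omega$ the function
$P_g(x)=P(gx)$ is therefore a solution of~(\ref{Eq_Main}) on $G$ with the same
$\lambda$. It is not identically zero, because slices are maximally totally real.
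Unless stated otherwise, the positive constants $c,C$ depend only on $G$ and $\lambda$.

\begin{lemma}\label{Lem_Distr}
The plurisubharmonic function $\varphi=\log|P|^2$ satisfies $\DC\varphi=\lambda$ on
$\Omega$ in the sense of distributions.
\end{lemma}

\begin{proof}
Put $\varphi_\varepsilon=\log(|P|^2+\varepsilon)$ and $|\nabla P|^2=\sum|Z_aP|^2$.
Using~(\ref{Eq_Main}) we find, where $P\neq0$,
\begin{align*}
\DC\varphi_\varepsilon-\frac{\lambda|P|^2}{|P|^2+\varepsilon}
&=\frac{\bar P}{P}\cdot
\frac{\varepsilon\la\nabla P,\nabla P\ra}{(|P|^2+\varepsilon)^2},\\
m_\varepsilon:=\sum Z_a\bar Z_a\varphi_\varepsilon
&=\frac{\varepsilon|\nabla P|^2}{(|P|^2+\varepsilon)^2}.
\end{align*}
The first expression has modulus $q\,m_\varepsilon$, where
$q=|\la\nabla P,\nabla P\ra|/|\nabla P|^2\le1$. It suffices to show that
$q\,m_\varepsilon\to0$ in $L^1_{loc}$.

By the Poincar\'e--Lelong formula, the measures $m_\varepsilon$ converge weakly to a
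measure $m$ carried by the regular part of the hypersurface $\{P=0\}$. Near a regular
point write $P=s^ke^h$ with $ds\ne0$. The double pole in $\DC\log P=\lambda$ must
cancel, so $\la\nabla s,\nabla s\ra=0$ on $\{s=0\}$. Since $\nabla P$ is proportional
to $k\nabla s+s\nabla h$, the function $q$ tends to zero at every regular point. Hence
for $\delta>0$ the closure of $\{P\ne0,\ q\ge\delta\}$ is $m$--null, and the
$m_\varepsilon$--measure of any compact part of it tends to zero. On its complement
$q\,m_\varepsilon\le\delta m_\varepsilon$. Letting $\delta\to0$ proves the lemma.
\end{proof}

\begin{lemma}\label{Lem_Mono}
Let $\psi$ be a smooth plurisubharmonic function near a slice, with
$\DC\psi=\lambda$. Put $\Theta_{ab}=Z_a\bar Z_b\psi$ and $e=\tr\Theta\ge0$. Then on the
slice $\Delta\psi=2\re\lambda+2e$, and for concentric balls with $s<r$,
\[
s^{2-n}\int_{B_s}e\le C\,r^{2-n}\int_{B_r}e .
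\]
\end{lemma}

\begin{proof}
The first formula follows by expanding $\sum(Z_a+\bar Z_a)^2\psi$. Next,
\[
\sum_aX_a\Theta_{ab}=\bar Z_b\DC\psi+\sum_aZ_a\bar Z_a\bar Z_b\psi
=\bar Z_be+\sum_{a,c}c_{abc}\Theta_{ac}.
\]
The matrix $S=\re\Theta$ is symmetric and non--negative, with trace $e$. Taking real
parts gives $2\sum_aX_aS_{ab}=X_be$. Since $\nabla_{X_a}X_b=\frac12[X_a,X_b]$, this
says that the tensor $T=e\cdot\mathrm{Id}-2S$ on the slice is divergence free.

Now the usual stress--energy argument applies. Let $d$ be the distance from the centre
and $V=d\,\nabla d$, so that $\nabla V=\mathrm{Id}+O(d^2)$. Then
\[
s\int_{\partial B_s}e\ \ge\int_{\partial B_s}T(V,\nabla d)
=\int_{B_s}\la T,\nabla V\ra\ \ge(n-2-Cs^2)\int_{B_s}e .
\]
Thus $\exp(Cs^2)\,s^{2-n}\int_{B_s}e$ is non--decreasing in $s$.
\end{proof}

We apply this to the regularizations
\[
\varphi^\varepsilon(z)=\int_{\g_{\C}}\varphi(\exp(\varepsilon\zeta)z)\,
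\theta(\zeta)\,d\zeta ,
\]
where $\theta$ is a smooth radial probability density with compact support. Near any
given slice in $\Omega$, and for small $\varepsilon$, these are smooth and
plurisubharmonic. They satisfy $\DC\varphi^\varepsilon=\lambda$, because $\DC$ commutes
with left translations. They decrease pointwise to $\varphi$ as $\varepsilon\to0$, and
so converge in $L^1$ on the slice. Consequently
\[
\mu_g=\Delta\log|P_g|^2-2\re\lambda
\]
is a positive measure on $G$ of total mass $-2\re\lambda\cdot\operatorname{vol}G$, and
\begin{equation}\label{Eq_Mono}
s^{2-n}\mu_g(B_s(x))\le C\,r^{2-n}\mu_g(B_r(x))\qquad\text{for }s<r .
\end{equation}
Let $\Psi(g)$ be the mean value of $\log|P_g|^2$ on $G$. Let $\Gamma$ be the Green
function of $G$ with mean value zero, so that $-C\le\Gamma(x,y)\le Cd(x,y)^{2-n}$. Then
\begin{equation}\label{Eq_Green}
\log|P_g|^2=\Psi(g)-\int_G\Gamma(\cdot,y)\,d\mu_g(y).
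\end{equation}

\medskip

\textbf{Analytic continuation.} The next two lemmas say that the zeros of $P$ in a
slice are uniformly of codimension two, and that $P$ has a large radius of convergence
away from them.

\begin{lemma}\label{Lem_Cover}
Let $gG\subset\Omega$ and $s<r<r_0/2$. The zeros of $P_g$ in any ball of radius $r$ can
be covered by at most $C(r/s)^{n-2}$ balls of radius $s$.
\end{lemma}

\begin{proof}
By~(\ref{Eq_Mono}) and the bound on the total mass, $\mu_g(B_t)\le Ct^{n-2}$ for all
balls. We claim that
\begin{equation}\label{Eq_Lower}
\mu_g(B_t(x))\ge c\,t^{n-2}\qquad\text{if }P_g(x)=0 .
\end{equation}
Put $\delta=t^{2-n}\mu_g(B_t(x))$. By~(\ref{Eq_Mono}),
$\mu_g(B_{t'}(x))\le C\delta\,t'^{\,n-2}$ for all $t'<t$. By~(\ref{Eq_Green}), as
$\varepsilon\to0$ the mean value of $\log|P_g|^2$ over $B_\varepsilon(x)$ is at least
\[
O(1)-C\int_G\max\{d(x,y),\varepsilon\}^{2-n}\,d\mu_g(y)\ \ge\
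O(1)-C\delta\log(1/\varepsilon).
\]
Here the terms $O(1)$ may depend on $g$ and $t$, but $C$ does not. Since $P_g(x)=0$,
the same mean value is at most $O(1)-2\log(1/\varepsilon)$. Hence $\delta\ge2/C$, which
is~(\ref{Eq_Lower}).

Take a maximal $s$--separated set of zeros in the given ball. The balls of radius $s/2$
around its points are disjoint and lie in a ball of radius $2r$. The two bounds on
$\mu_g$ now estimate their number.
\end{proof}

For a unit vector $\eta\in\g$, regarded as a left invariant vector field, put
\[
U_k=\frac1k\log\Bigl|\frac{\eta^kP}{k!}\Bigr|,\qquad U=\limsup_{k\to\infty}U_k .
\]
Thus $e^{-U(z)}$ is the radius of convergence of the Taylor series of
$t\mapsto P(z\exp t\eta)$. The functions $U_k$ are plurisubharmonic on $\Omega$ or
identically $-\infty$. By~(\ref{Eq_Lip}) and the Cauchy estimates they are locally
uniformly bounded above, and $e^{-U}\ge\tau-\sigma$.

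\begin{lemma}\label{Lem_Radius}
If $gG\subset\Omega$ and $P_g$ has no zeros in $B_s(x)$, then $U(gx)\le\log(C/s)$.
\end{lemma}

\begin{proof}
On $B_s(x)$ write $P_g=e^H$, so that $\Delta H=\lambda$. Since $\eta$ commutes with
$\Delta$, all functions $\eta^kH$ with $k\ge1$ are harmonic. Applying the interior
gradient estimate $k$ times on balls of radius $s/2k$ gives
\[
|\eta^{k+1}H(x)|\le(Ck/s)^k\sup_{B_{s/2}(x)}|\eta H| .
\]
So the Taylor series of $H(x\exp t\eta)$, and hence that of its exponential, has radius
of convergence at least $cs$.
\end{proof}

\begin{proposition}\label{Prop_Entire}
The function $P$ extends holomorphically to $\GC$.
\end{proposition}

\begin{proof}
Suppose that $\tau<\infty$. In this proof the constants may also depend on $\tau$. Let
$C_0$ be the constant in~(\ref{Eq_Taylor}) for the set $\{\tau/2\le\sigma\le\tau\}$,
and put $A=C_0+2$. For small $r>0$ consider the shell
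\[
\mathcal W=\{\tau-2Ar^2<\sigma<\tau-Ar^2\}.
\]
We first show that, for every unit vector $\eta\in\g$,
\begin{equation}\label{Eq_Gain}
e^{-U}\ge c\,r^{7/4}\qquad\text{on }\mathcal W .
\end{equation}

Fix $z\in\mathcal W$ and put
\[
\mathcal E=\{\zeta\in\g_{\C}:\ |\zeta|<r,\ |\la\zeta,\xi_z\ra|<r^2\}.
\]
This is a balanced domain of volume at least $c\,r^{2n+2}$. By~(\ref{Eq_Taylor}),
$\sigma\le\tau-r^2$ on $z\exp\mathcal E$, so $U\le\log(1/r^2)$ there. Put $s=r^{3/2}$.
Call $\zeta\in\mathcal E$ \textit{bad} if the slice through $z\exp\zeta$ contains a
zero of $P$ at distance less than $s$ from this point.

To estimate the volume of the bad set, write $\exp\zeta=\exp(iy)\exp(x)$ with
$x,y\in\g$. This is a smooth change of coordinates near $0$, and
$x+iy=\zeta+O(|\zeta|^2)$. So for $\zeta\in\mathcal E$ both $x$ and $y$ lie in the slab
\[
\Sigma=\{w\in\g:\ |w|<2r,\ |\la w,\xi_z\ra|<Cr^2\},
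\]
whose volume is at most $Cr^{n+1}$. Fixing $y$ fixes the slice. By
Lemma~\ref{Lem_Cover}, the corresponding bad values of $x$ are covered by
$C(r/s)^{n-2}$ Euclidean balls of radius $Cs$. Each of these meets $\Sigma$ in a set of
volume at most $Cs^{n-1}r^2$. By Fubini's theorem the bad set has volume at most
$C(s/r)\,r^{2n+2}$. For small $r$ this is less than half the volume of $\mathcal E$.

At the remaining points $U(z\exp\zeta)\le\log(C/s)$ by Lemma~\ref{Lem_Radius}. The
sub--mean value inequality for $\zeta\mapsto U_k(z\exp\zeta)$ on $\mathcal E$ and
Fatou's lemma now give, for small $r$,
\[
U(z)\le\tfrac12\log(C/r^{3/2})+\tfrac12\log(1/r^2).
\]
This is~(\ref{Eq_Gain}).

Fix $r$ so small that $c\,r^{7/4}>2Ar^2$. By Hartogs' lemma~\cite[Theorem~1.6.13]{Hor},
the series $\sum t^k\eta^kP(z)/k!$ converges locally uniformly on
$\mathcal W\times\{|t|<2Ar^2\}$. Given $z_*\in\partial\Omega$, take $\eta=\xi_{z_*}$
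and $t_0=\frac32Ar^2$. Then $z_*\exp(-it_0\eta)\in\mathcal W$, so
\[
z\longmapsto\sum_{k\ge0}\frac{(it_0)^k}{k!}\,(\eta^kP)\bigl(z\exp(-it_0\eta)\bigr)
\]
is holomorphic near $z_*$. If $z\in\Omega$ is close to $z_*$, then $\sigma$ decreases
along the path $z\exp(-it\eta)$, $0\le t\le t_0$. The path therefore lies in $\Omega$,
and the sum equals $P(z)$. Thus $P$ extends across every point of the compact smooth
hypersurface $\partial\Omega$, and hence to some $\Omega_{\tau'}$ with $\tau'>\tau$.
This is a contradiction.
\end{proof}

Denote by $\C[G]$ the algebra of regular functions on $\GC$. Its elements are the
matrix coefficients of finite dimensional representations of $G$.

\begin{theorem}\label{Thm_Alg}
Every real analytic solution of~(\ref{Eq_Main}) on $G$ belongs to $\C[G]$.
\end{theorem}

\begin{proof}
We first bound the growth of $\Psi$. Let $\Psi^\varepsilon(g)$ be the mean value of
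$\varphi^\varepsilon$ on $gG$. Let $\alpha$ be the restriction of the $1$--form
$d\varphi^\varepsilon\circ J$ to this slice, where $J$ is the complex structure of
$\GC$. Up to a constant factor, $d\alpha$ is the restriction of the positive form
$i\partial\bar\partial\varphi^\varepsilon$. Hence $|d\alpha|\le Ce$ in the notation of
Lemma~\ref{Lem_Mono}, and $\int_G|d\alpha|\le C$.

For $\xi\in\g$ let $K_\xi$ be the corresponding right invariant vector field on $G$.
The derivative of $\Psi^\varepsilon(g\exp it\xi)$ at $t=0$ is the mean value of
$\alpha(K_\xi)$. Right invariant fields are divergence free, so
\[
\int_G\alpha([K_{\xi'},K_{\xi''}])=-\int_Gd\alpha(K_{\xi'},K_{\xi''}).
\]
Since $\g=[\g,\g]$, the derivative is bounded by $C|\xi|$, uniformly in $g$ and
$\varepsilon$. Therefore $\Psi(\exp i\xi)\le\Psi(1)+C|\xi|$. By~(\ref{Eq_Green}) we
have $\log|P_g|^2\le\Psi(g)+C$. So there is a constant $C_P$ such that
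\begin{equation}\label{Eq_Growth}
\sup_{x\in G}|P(\exp(i\xi)x)|\le C_P\,e^{C|\xi|}.
\end{equation}

Let $\pi$ be an irreducible unitary representation of $G$ with highest weight $\nu$,
and put $\hat P=\int_GP(x)\pi(x)^{-1}dx$. The identity
\[
\int_GP(gx)\,\pi(x)^{-1}dx=\hat P\,\pi(g)
\]
holds for $g\in G$, and hence for all $g\in\GC$. Suppose that $\hat P\ne0$. The
$G$--translates of a highest weight vector span the representation, so $\hat Pw\ne0$
for one of them. For a suitable unit vector $\xi$ we have
$\pi(\exp it\xi)w=e^{t|\nu|}w$. Letting $t\to\infty$ in~(\ref{Eq_Growth}) gives
$|\nu|\le C$. Thus the Peter--Weyl expansion of $P$ is finite.
\end{proof}

\begin{remark}
Theorem~\ref{Thm_Alg} is in the spirit of the result of Ababou, Baird and
Brossard~\cite{ABB} that a harmonic morphism $\mathbb R^p\to\mathbb R^q$ with $q\ge3$
is polynomial. The use of the logarithm of a radius of convergence as a subharmonic
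function is the classical method of Hartogs.
\end{remark}

\section{Stable harmonic maps as holomorphic maps.}\label{S_Stable}

\textbf{Algebraic preliminaries.} Fix a maximal torus of $G$ and a Weyl chamber, and
identify weights with vectors of the Lie algebra $\mathfrak t$ by means of the metric.
Let $(\pi_\nu,V_\nu)$ be the irreducible representation with highest weight $\nu$. A
function of \textit{type} $\nu$ is one of the form $\tr(B\pi_\nu(x))$ with
$B\in\operatorname{End}V_\nu$. The vector fields $Z_a$ preserve the type. On functions
of type $\nu$ the Laplacian acts by the scalar $-c(\nu)$, where
\[
c(\nu)=|\nu+\rho|^2-|\rho|^2
\]
and $\rho$ is half the sum of the positive roots. We use two standard facts about a
dominant weight $\beta$ of $V_\nu$: if $|\beta|=|\nu|$, or if $c(\beta)=c(\nu)$, then
$\beta=\nu$. We also use that $\C[G]$ is a unique factorization domain, which holds
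because $G$ is simply connected~\cite{Pop74}.

Choose $H$ in the open Weyl chamber such that $\nu\mapsto\la\nu,H\ra$ is injective on
the weight lattice, and order the weights by this function. Then $0$ is the least
dominant weight. For non--zero $S\in\C[G]$ let $\nu(S)$ be the largest type occurring
in $S$. The following is well known, see~\cite{Pop86}.

\begin{lemma}\label{Lem_Top}
For non--zero $S,S'\in\C[G]$ we have $\nu(SS')=\nu(S)+\nu(S')$.
\end{lemma}

\begin{proof}
Expand $S(x\exp(-itH)y)=\sum_\omega e^{t\la\omega,H\ra}S_\omega(x,y)$, where $\omega$
runs over weights. By irreducibility, the largest $\omega$ with $S_\omega\not\equiv0$
is $\nu(S)$. The regular functions on $\GC\times\GC$ form an integral domain, so
leading terms multiply.
\end{proof}

\begin{proposition}\label{Prop_Eigen}
Let $F$ be a normalized lift of a pseudo harmonic morphism $u:G\to\PP^N$. Then the
components of $F$ lie in $\C[G]$, and there are constants $\kappa,\Lambda$ such that
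\begin{equation}\label{Eq_Eigen}
\la\nabla P,\nabla Q\ra=\kappa PQ,\qquad \Delta P=\Lambda P
\end{equation}
for all components $P,Q$.
\end{proposition}

\begin{proof}
By Lemma~\ref{Lem_Lift} and Theorem~\ref{Thm_Alg}, the map $u$ has a lift with
components in $\C[G]$. Dividing by their greatest common divisor we obtain a lift whose
components have no common zeros in $\GC$ outside a set of codimension at least two. A
lift satisfying~(\ref{Eq_Eigen}) is normalized. By the uniqueness in
Lemma~\ref{Lem_Lift}, it is therefore enough to prove~(\ref{Eq_Eigen}) for this lift.

Fix components $P,Q$ and put $f=P/Q$ on $\mathcal U=\{Q\ne0\}\subset\GC$. By analytic
continuation and~(\ref{Eq_Null}), we have $\DC f=0$ and
$\la\nabla f,\nabla(P'/Q)\ra=0$ on $\mathcal U$ for every component $P'$. Define
\[
D=\sum(Z_af)Z_a,\qquad v(z)=\sum(Z_af)(z)\,X_a\in\g_{\C}.
\]
Then
\[
D(Z_bf)=\tfrac12Z_b\la\nabla f,\nabla f\ra+\sum_{a,c}c_{abc}\,Z_af\,Z_cf=0 .
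\]
So $v$ is constant along the integral curves of $D$, and the local flow of $D$ is
\[
\Phi_t(z)=z\exp(t\,v(z)).
\]
This formula defines a holomorphic map $\mathcal U\times\C\to\GC$. The divergence of $D$
with respect to the invariant holomorphic volume form $\omega$ is $\DC f=0$, and
$D(P'/Q)=0$. Hence the identities
\begin{equation}\label{Eq_Flow}
\Phi_t^*\omega=\omega,\qquad P'\circ\Phi_t=(P'/Q)\cdot(Q\circ\Phi_t)
\end{equation}
hold for small $t$, and by analytic continuation for all $t\in\C$.

We claim that $Q(\Phi_t(z))$ never vanishes. Suppose that it vanishes for some $z$ and
$t$. By the first identity in~(\ref{Eq_Flow}), $\Phi_t$ is a local biholomorphism. By
the second, all components then vanish on the hypersurface $\{Q=0\}$ near $\Phi_t(z)$.
This contradicts the choice of the lift.

Next we claim that $v=v(z)$ is nilpotent. Let $v=v_s+v_n$ be its Jordan decomposition.
The Zariski closure of $\exp(\C v)$ is a commutative group. It contains an algebraic
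torus $T'$ whose Lie algebra $\mathfrak t'$ contains $v_s$. By~(\ref{Eq_Flow}) the
regular function $P-f(z)Q$ vanishes on $z\exp(\C v)$, and hence on $zT'$.
Differentiating at $z$ gives $\la v,\mathfrak t'\ra=0$. Since $v_n$ is nilpotent and
commutes with $\mathfrak t'$, we also have $\la v_n,\mathfrak t'\ra=0$. The torus $T'$
is conjugate to the complexification of a torus in $G$, so the scalar product is
non--degenerate on $\mathfrak t'$. Therefore $v_s=0$.

It follows that $t\mapsto Q(z\exp tv)$ is a polynomial. It has no zeros, so it is
constant, and $DQ=0$. In other words,
$Q\la\nabla P,\nabla Q\ra=P\la\nabla Q,\nabla Q\ra$. Exchanging $P$ and $Q$, we see
that the rational function
\[
\kappa=\frac{\la\nabla P,\nabla Q\ra}{PQ}
\]
does not depend on the components $P,Q$. Since $\log(P/Q)$ is harmonic, the same is
true of $\Lambda=\DC Q/Q=\DC\log Q+\kappa$. Both functions are thus regular outside a
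set of codimension two, so they lie in $\C[G]$. If $\kappa\ne0$, then
Lemma~\ref{Lem_Top} applied to $\kappa Q^2=\sum(Z_aQ)^2$ gives
$\nu(\kappa)+2\nu(Q)\le2\nu(Q)$. Hence $\kappa$ is constant. The equation
$\Lambda Q=\DC Q$ shows in the same way that $\Lambda$ is constant.
\end{proof}

A family of functions satisfying~(\ref{Eq_Eigen}) is called an \textit{eigenfamily}.
Gudmundsson and Sakovich~\cite{GS} introduced eigenfamilies in order to construct
harmonic morphisms. Proposition~\ref{Prop_Eigen} is a converse to their construction
for globally defined maps to $\PP^N$.

\medskip

\textbf{The classification.} Let $K\subset G$ be a closed subgroup. We give $M=G/K$ the
\textit{normal} metric, for which $G\to M$ is a Riemannian submersion. The fibres are
totally geodesic, so harmonic functions on open subsets of $M$ pull back to harmonic
functions. Recall that the Euler characteristic of $M$ is non--zero if and only if $K$
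contains a maximal torus of $G$~\cite{HS}.

\begin{theorem}\label{Thm_PHM}
Let $M=G/K$ be a normal homogeneous space of non--zero Euler characteristic, and let
$u:M\to\PP^N$ be a pseudo harmonic morphism. Then there are an irreducible
representation $(\pi,V)$ of $G$, a highest weight vector $w\in V$ spanning a
$K$--invariant line, and a linear map $L:V\to\C^{N+1}$ with no zeros on $\pi(G)w$,
such that
\[
u(xK)=[L\,\pi(x)w].
\]
\end{theorem}

\begin{proof}
Let $F=(F^0,\dots,F^N)$ be a normalized lift of the pull--back of $u$ to $G$. For
$k\in K$ the map $x\mapsto F(xk)$ is another normalized lift. Hence
\[
F(xk)=\chi(k)F(x)
\]
for a unitary character $\chi$ of $K$. Write $d\chi=i\la\beta,\cdot\ra$ with
$\beta\in\mathfrak k$. The vector $\beta$ is fixed by $\operatorname{Ad}K$. Choose a
maximal torus of $G$ inside $K$. Then $\beta\in\mathfrak t$, and we choose the Weyl
chamber so that $\beta$ is dominant.

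Consider the complex vector field
\[
\vartheta=|F|^{-2}\sum_j\overline{F^j}\,\nabla F^j
\]
on $G$. It is invariant under right translations by $K$, and
$\la\vartheta,\vartheta\ra=\kappa$ by~(\ref{Eq_Eigen}). Its vertical part is the left
invariant field $i\beta$. Its horizontal part therefore descends to a complex vector
field $\vartheta_M$ on $M$ with
\[
\la\vartheta_M,\vartheta_M\ra=\kappa+|\beta|^2 .
\]
Suppose that this constant equals $a^2\ne0$. Then the real vector field
$\re(\vartheta_M/a)$ has length at least $1$ everywhere, which contradicts the
Poincar\'e--Hopf theorem. Hence $\kappa=-|\beta|^2$.

Let $P$ be a component of $F$ and put $\nu=\nu(P)$. By~(\ref{Eq_Eigen}), $P$ and $P^2$
are eigenfunctions of $\Delta$ with eigenvalues $\Lambda$ and $2\Lambda+2\kappa$. By
Lemma~\ref{Lem_Top} these eigenvalues are $-c(\nu)$ and $-c(2\nu)$. It follows that
$\kappa=-|\nu|^2$, and so $|\nu|=|\beta|$.

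Let $\tr(B\pi_{\nu'}(x))$ be a non--zero isotypic part of $P$. The equivariance of $F$
gives $\pi_{\nu'}(k)B=\chi(k)B$ for all $k\in K$. In particular, the image of $B$
consists of vectors of weight $\beta$. Taking $\nu'=\nu$ and using $|\nu|=|\beta|$, we
get $\nu=\beta$. For arbitrary $\nu'$ we have $c(\nu')=-\Lambda=c(\beta)$, so again
$\nu'=\beta$. Thus $P$ is of pure type $\beta$. The image of $B$ is the highest weight
line $\C w\subset V_\beta$, and $K$ acts on this line by $\chi$. So every component of
$F$ is a linear function of $\pi_\beta(x)w$.
\end{proof}

A simply connected compact symmetric space is a product of irreducible ones. We write
it as $M=M_1\times\dots\times M_p\times M'$, where $M_1,\dots,M_p$ are the irreducible
Hermitian factors and $M'$ is the product of the others.

\begin{theorem}\label{Thm_Main}
Let $M$ be a simply connected compact symmetric space of non--zero Euler
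characteristic, and let $Y$ be an irreducible Hermitian symmetric space of compact
type. For a smooth map $u:M\to Y$ the following are equivalent:
\begin{itemize}
\item[(i)] $u$ is a stable harmonic map;
\item[(ii)] $u$ is a pseudo harmonic morphism;
\item[(iii)] $u$ factors through a map $M_1\times\dots\times M_p\to Y$, which is
holomorphic after the complex structures of some factors $M_j$ are reversed;
\item[(iv)] $u$ minimizes the energy in its homotopy class.
\end{itemize}
\end{theorem}

\begin{proof}
Clearly (iv) implies (i), and (i) implies (ii) by Proposition~\ref{Prop_Stable}.

Assume (ii). Every irreducible factor of $M$ has non--zero Euler characteristic, so it
is not a group manifold. It is therefore of the form $G_j/K_j$, with $G_j$ simple and
simply connected and with a normal metric. Put $G=\prod G_j$ and $K=\prod K_j$. Embed
$Y$ holomorphically into some $\PP^N$ and apply Theorem~\ref{Thm_PHM}. The highest
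weight $\beta=\sum\beta_j$ from its proof has $\beta_j$ in the centre of
$\mathfrak k_j$, and $V=\bigotimes V_{\beta_j}$.

If $\beta_j=0$, then $G_j$ acts trivially on $V$, and $u$ does not depend on the $j$th
factor. This is always the case for a non--Hermitian factor, because then
$\mathfrak k_j$ has trivial centre. If $\beta_j\ne0$, then $\operatorname{ad}\beta_j$
acts on $\mathfrak p_j=\mathfrak k_j^\perp\subset\g_j$ as a non--zero multiple of the
complex structure $J_j$. One of the two eigenspaces of $J_j$ in
$\mathfrak p_j\otimes\C$ is the sum of the root spaces with $\la\alpha,\beta_j\ra>0$,
so it annihilates $w$. Reversing $J_j$ if necessary, we may assume that this eigenspace
is $\mathfrak p_j^{0,1}$. Then $\xi\mapsto d\pi(\xi)w$ is complex linear on
$\mathfrak p_j$. By equivariance, $xK\mapsto[\pi(x)w]$ is holomorphic in the $j$th
variable, and hence so is $u$. This proves (iii).

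Finally, assume (iii). A holomorphic map between compact K\"ahler manifolds minimizes
the energy in its homotopy class~\cite{Lich}. Given a map homotopic to $u$, apply this
to its restriction to each submanifold $M_1\times\dots\times M_p\times\{x'\}$ and
integrate over $x'\in M'$. This gives (iv).
\end{proof}

Hermitian symmetric spaces of compact type are simply connected and have positive Euler
characteristic. We thus obtain the result announced in the introduction.

\begin{corollary}\label{Cor_Main}
Every stable harmonic map between irreducible Hermitian symmetric spaces of compact
type is holomorphic or antiholomorphic.\qed
\end{corollary}

A map to a Riemannian product is a stable harmonic map if and only if each of its
projections is. So Theorem~\ref{Thm_Main} also describes the stable harmonic maps to
reducible targets, and it has the following consequence.

\begin{corollary}
Let $M$ be a simply connected compact symmetric space of non--zero Euler characteristic
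without Hermitian factors. Then every stable harmonic map from $M$ to a Hermitian
symmetric space of compact type is constant.\qed
\end{corollary}

\begin{example}[Grassmannians and quadrics]
Let $M$ and $Y$ be irreducible Hermitian symmetric spaces of compact type. Since
$b_2(M)=1$, a non--constant holomorphic map $M\to Y$ is finite. Hence every stable
harmonic map $M\to Y$ is constant if $\dim M>\dim Y$. If $M$ is not a projective space,
then every finite holomorphic self--map of $M$ is an automorphism~\cite{PS}. In that
case the non--constant stable harmonic maps $M\to M$ are exactly the holomorphic and
the antiholomorphic automorphisms. This applies to the Grassmannians $Gr_k(\C^m)$ with
$2\le k\le m-2$ and to the quadrics of dimension at least three.
\end{example}

\begin{remark}
The condition on the Euler characteristic cannot be dropped from
Theorem~\ref{Thm_Main}. The Hopf map $S^{2k+1}\to\PP^k$ is a non--constant pseudo
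harmonic morphism, since the linear coordinates on $\C^{k+1}$ restrict to an
eigenfamily on the sphere. For symmetric spaces of compact type with zero Euler
characteristic, Proposition~\ref{Prop_Eigen} still shows that stable harmonic maps to
$Y$ come from eigenfamilies, but we do not classify them.
\end{remark}

\end{document}
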